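\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\def\prf{\noindent{\bf Proof. }}
\def\qed{\hfill$\square$\medskip}
\def\RR{{\mathbb R}}
\def\E{{\mathsf E}}
\def\P{{\mathsf P}}
\def\cB{\mathcal{B}}
\def\cE{\mathcal{E}}
\def\cL{\mathcal{L}}
\def\cM{\mathcal{M}}
\def\cR{\mathcal{R}}
\def\eps{\varepsilon}

\begin{document}

\title{Zero modes and scaling exponents in Kraichnan's model.}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section*{Introduction}
This note proves the zero mode description of a passive scalar in
Kraichnan's model \cite{kr}, and the two classical formulas for its
exponents. A scalar $\theta$ on $\RR^d$, $d\geq 2$, is forced at large
scale. It is carried by an incompressible Gaussian velocity, white in
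time, whose spatial increments have variance of order $|x|^\xi$, with
$0<\xi<2$. It was predicted in 1995 \cite{gk,cfkl,ss} that for even
$n$,
\begin{equation}\label{law}
\E[(\theta(x)-\theta(y))^n]\sim {\rm const}\cdot|x-y|^{\zeta_n}
\qquad\mbox{as } |x-y|\to 0,
\end{equation}
where $\zeta_n$ does not depend on the forcing and is the degree of a
zero mode, a homogeneous function conserved on average by the
$n$-point motion. Formal perturbation theory gave
\begin{equation}\label{formula}
\zeta_n=\frac n2\,(2-\xi)-\frac{n(n-2)}{2(d+2)}\,\xi\,(1+o(1)),
\end{equation}
both as $\xi\to0$ \cite{gk,bgk} and as $d\to\infty$ \cite{cfkl,cf};
see the review \cite{fgv}. The operators involved degenerate on the
diagonals, and to our knowledge neither (\ref{law}) nor
(\ref{formula}) had been proved for any $n>2$. Earlier rigorous work
constructs the flow \cite{ibv,fcn}, bounds the correlation functions
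\cite{hak}, and treats second moments sharply \cite{ggm,dgp,row}. We
prove (\ref{law}) for all $d$ and $\xi$ (Theorem \ref{th:law}), and
(\ref{formula}) in both limits (Theorem \ref{th:formula}).

The method comes from Le Jan and Raimond's construction of sticky
flows \cite{sticky}. In a compatible family of semigroups, functions
of fewer variables form an invariant subspace, a two-point estimate
gives the strong Feller property for every $n$, and an extension of De
Finetti's theorem produces a flow of kernels. Here the strong Feller
property supplies compactness. The flow supplies a notion of
positivity which survives in the quotient by the functions of fewer
variables. Viewing $\zeta_n$ as an eigenvalue of a rescaled motion is
an idea from physics \cite{slow,gz}, and a Perron--Frobenius picture
was proposed for shell models in \cite{tm}. Our argument for
simplicity is in the spirit of the theory of products of random
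matrices \cite{bl}.

\section{The compatible family of Kraichnan's model.}
We write $\gamma=2-\xi$, $\hat x=x/|x|$, $x_{ij}=x_i-x_j$ and
$u_{ij}=|x_{ij}|^\gamma$. For a signed measure $\mu$ on $\RR^d$, set
$\|\mu\|_N=\int(1+|x|)^Nd|\mu|$.

For $0<m\leq1$, let $W$ be the Brownian vector field with covariance
$${\mathsf C}_m(x)=c_0\int e^{ik\cdot x}\,
\frac{I-\hat k\otimes\hat k}{(m^2+|k|^2)^{(d+\xi)/2}}\,dk.$$
The constant $c_0$ only fixes the unit of time. We choose it so that,
as $m\to0$, the matrices $a_m={\mathsf C}_m(0)-{\mathsf C}_m$ increase
locally uniformly to
\begin{equation}\label{a}
a(x)=\frac{|x|^\xi}{d\gamma}
\Big(I+\frac{\xi}{d-1}(I-\hat x\otimes\hat x)\Big).
\end{equation}
Constants below never depend on $m$.

We take the following facts from \cite{ibv} (see in particular its
sections 3 and 10) and \cite{fcn}. There is a flow of kernels
$K^m_{s,t}$, which is a function of the increments of $W$ and has
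Feller $n$-point motions. These motions are realized by {\em
particles} $X^i$. Given $W$, the particles are independent with
transition kernels $K^m$, and they solve $dX=W(X,dt)$ in a filtration
for which $W$ is Brownian. The distance between two particles is the
diffusion with generator
$$L=r^{1-d}\partial_r\,r^{d-1}\bar a_m(r)\,\partial_r,\qquad
\bar a_m(|x|)=\hat x\cdot a_m(x)\hat x,$$
for which $0$ is an entrance boundary. The law of the flow is
invariant under isometries. Changing the units of length and time by
$\lambda$ and $\lambda^\gamma$ replaces $m$ by $\lambda m$.

\begin{lemma}\label{two}
\begin{description}
\item[(i)] For $p\geq2$,
$\|X^1_t-X^2_t\|_{L^p}^\gamma\leq|X^1_0-X^2_0|^\gamma+C_pt$.
\item[(ii)] For $t>0$, $K^m_{0,t}(x)$ has a density $\rho^x_t$, and
for $|x-y|\leq1$,
$$\E\|\rho^x_t\|_{L^2}^2\leq C_t,\qquad
\E\|\rho^x_t-\rho^y_t\|_{L^2}^2\leq C_t|x-y|^\gamma.$$
\end{description}
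\end{lemma}
For fixed $m$, the first bound in (ii) is in \cite{dgp}.

\medskip
\prf {\bf (i)}: Since $a_m\leq a$, It\^o's formula and H\"older's
inequality show that $y(t)=\E|X^1_t-X^2_t|^p$ satisfies
$y'\leq C_py^{1-\gamma/p}$.

{\bf (ii)}: The semigroup $p_t$ generated by $L$ is symmetric on the
radial functions in $L^2(\RR^d)$. Set
$\cE(f)=\int(\bar a_m|\nabla f|^2+f^2)dx$. Since
$\bar a_m\geq\bar a_1\geq c(r\wedge1)^\xi$, the Cauchy--Schwarz
inequality along a ray gives
$f(r)^2\leq C\cE(f)(r\wedge1)^{\gamma-d}$. Splitting at the radius
$s\leq1$, we get
$$\|f\|_{L^2}^2\leq Cs^\gamma\cE(f)
+Cs^{\frac{\gamma-d}2}\cE(f)^{\frac12}\|f\|_{L^1}
\leq C\big(s^\gamma\cE(f)+s^{-d}\|f\|_{L^1}^2\big).$$
The last bound is trivial for $s>1$, so this is a Nash inequality. By
\cite[Theorem 2.1]{cks}, $\|p_t\|_{L^1\to L^\infty}\leq C_t$. By the
spectral theorem, the same bound holds for
$Lp_t=p_{t/3}(Lp_{t/3})p_{t/3}$.

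Let $\eta$ be a radial mollifier and $f=p_t(\eta*\eta)$. Then
$r^{d-1}\bar a_mf'(r)=\int_0^rLf(s)s^{d-1}ds$; there is no constant of
integration because $f$ is bounded. Thus $|f(r)-f(0)|\leq C_tr^\gamma$
for $r\leq1$. Now
\begin{eqnarray*}
\E\|\eta*K^m_{0,t}(x)\|_{L^2}^2&=&f(0),\\
\E\|\eta*(K^m_{0,t}(x)-K^m_{0,t}(y))\|_{L^2}^2&=&2f(0)-2f(|x-y|),
\end{eqnarray*}
and it remains to let $\eta$ tend to $\delta_0$. \qed

To remove the cutoff $m$, we observe the particles from an additional
particle $X^0$ started at the origin.

\begin{theorem}\label{th:flow}
\begin{description}
\item[(i)] As $m\to0$, the transition probabilities of
$(X^i-X^0)_{1\leq i\leq n}$ converge weakly. The limits $\P^{(n)}_t$
form a compatible family of Feller semigroups. For $t>0$,
$\P^{(n)}_t(x,\cdot)$ is continuous in $x$ for the total variation
norm.
\item[(ii)] There is a flow of kernels $K$ with
$\E[K_{0,t}^{\otimes n}]=\P^{(n)}_t$. For $t>0$, $K_{0,t}(x)$ is
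a.s.\ absolutely continuous, and for all $N$ and $p$,
$\E\|K_{0,t}(x)-K_{0,t}(y)\|_N^p\to0$ as $y\to x$.
\end{description}
\end{theorem}
\prf {\bf (i)}: Use Lemma \ref{two} (ii) in the ball of radius $R$
around a particle issued from $x$, and Lemma \ref{two} (i) outside
this ball. For $|x-y|\leq 1$, this gives
$$\E\|K^m_{0,t}(x)-K^m_{0,t}(y)\|_0\leq\eps_t(|x-y|),\qquad
\eps_t(r)=C_t\inf_{R>0}(R^{d/2}r^{\gamma/2}+R^{-1}).$$
As in \cite{sticky}, we now change one starting point at a time. The
$n$-point transition probabilities from $x$ and from $y$ differ in
total variation by at most $\sum_i\eps_t(|x_i-y_i|)$.

On translation invariant functions of $n$ points, the generators
converge to
$$\cL_n=-\sum_{i<j}a(x_{ij}):\nabla_i\nabla_j.$$
Its coefficients are smooth off the diagonals, so its martingale
problem is locally well posed there. By (\ref{a}), each $u=u_{ij}$
solves
\begin{equation}\label{bessel}
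du=dt+\sqrt{2\gamma u/d}\;dB_t.
\end{equation}
This is a multiple of a squared Bessel process of dimension
$2d/\gamma>2$, so there is neither collision nor explosion. Hence the
laws converge when $0,x_1,\dots,x_n$ are distinct
\cite[Chapter 11]{sv}. By equicontinuity they converge for all $x$,
locally uniformly. The semigroup property, compatibility and the total
variation estimate pass to the limit. Finally, $Y=X^i-X^0$ satisfies
$\E|Y_t-Y_0|^2\leq Ct(1+|Y_0|^\xi)$ for $t\leq1$. This gives continuity
at $t=0$, and shows that functions vanishing at infinity are
preserved.

{\bf (ii)}: By the extension of De Finetti's theorem in \cite{fcn},
every compatible family of Feller semigroups consists of the $n$-point
motions of a flow of kernels. The mollified estimates in the proof of
Lemma \ref{two} involve only two points, so they pass to the limit.
Thus Lemma \ref{two} (ii) holds for $K$. We conclude by truncation,
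using Lemma \ref{two} (i). \qed

A function of $n$ points is called {\em invariant} if it is unchanged
by permutations of the points and by isometries of $\RR^d$. A function
which is only unchanged by isometries will be identified with its
symmetrization. We drop the superscript in $\P_t^{(n)}$. This
semigroup preserves invariant functions, and with
$D_\lambda f(x)=f(\lambda x)$ we have
\begin{equation}\label{scaling}
\P_tD_\lambda=D_\lambda\P_{\lambda^\gamma t}.
\end{equation}

Let $\chi\neq0$, the spatial covariance of the forcing, be smooth,
radial, compactly supported and positive definite. Given $K$, the
{\em stationary scalar} $\theta$ is the centered Gaussian field with
covariance $\int_0^\infty K_{0,t}^{\otimes2}\chi\,dt$, where $\chi$
stands for $\chi(x_1-x_2)$. Its correlation functions are those of the
scale invariant model at zero diffusivity \cite{fgv}:
$$F_n(x)=\sum_{\rm pairings}\E_x\Big[\prod_{\{i,j\}}
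\int_0^\infty\chi(X^i_t-X^j_t)\,dt\Big].$$
Since (\ref{bessel}) is transient, these integrals have moments of all
orders, uniformly in $x$. Hence $F_n$ is bounded and
$|F_n-\P_tF_n|\leq Ct$, so $F_n$ is continuous. Integrating
$\cL_2F_2=-\chi$ along a ray gives
\begin{equation}\label{F2}
|F_2(0)-F_2(r)|\leq\chi(0)r^\gamma,\qquad
F_2(0)-F_2(r)\sim\chi(0)r^\gamma\quad(r\to0).
\end{equation}

\section{Reducible functions and zero modes.}
Fix an even integer $n=2q$, and set
$$w_{ij}=\sqrt d\,(u_{ij}-1),\qquad
\omega=1+\sum_{i<j}|w_{ij}|^{q+1}.$$
Let $\cB$ be the space of continuous invariant functions $f$ which are
$o(\omega)$ as $\omega\to\infty$, with the norm $\sup|f|/\omega$.

Let $N=n+2+d$, and let $\cM$ be the space of signed measures on
$\RR^d$ with total mass zero and $\|\mu\|_N<\infty$. Its closed balls
are weakly compact. A function on $\cM$ will be called continuous if
it is weakly continuous on each ball. For $f\in\cB$, we write
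$f(\mu)=\int f\,d\mu^{\otimes n}$. This is a continuous function on
$\cM$, and $|f(\mu)|\leq C\|f\|\,\|\mu\|_{n+2}^n$.

\begin{definition}
A function $f\in\cB$ is {\em reducible} if $f(\mu)=0$ for all
$\mu\in\cM$. We denote by $\cR$ the space of reducible functions. A
{\em zero mode} of degree $\zeta$ is a nonzero element $Z$ of
$\cB/\cR$ such that $\P_tZ=Z$ and $D_\lambda Z=\lambda^\zeta Z$ for
all $t,\lambda>0$.
\end{definition}
By polarization, $f$ is reducible if and only if it is a sum of
functions each of which omits one variable. The space $\cR$ is closed.
It is preserved by $D_\lambda$, and also by $\P_t$, since
$\P_tf(\mu)=\E[f(\mu K_{0,t})]$.

Let $\mu_s$ be the image of $\mu K_{0,e^s-1}$ under
$x\mapsto e^{-s/\gamma}x$. By scaling, this is a homogeneous Markov
process on $\cM$, and
$$\E[f(\mu_s)]=T_sf(\mu),\qquad\mbox{where}\quad
T_s=\P_{e^s-1}D_{e^{-s/\gamma}}.$$
By (\ref{bessel}), under the Markov semigroup $T_s$ each $w=w_{ij}$
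solves
$$dw=-w\,ds+\big(2\gamma(1+w/\sqrt d)\big)^{1/2}dB_s.$$
It\^o's formula for $|w|^{q+1}$ then gives
\begin{equation}\label{lyap}
T_s\omega\leq e^{-(q+1/2)s}\omega+C,
\qquad\mbox{where $C$ depends only on $n$.}
\end{equation}

For $\mu\in\cM$, set
$$M(\mu)=-\iint|x-y|^\gamma\mu(dx)\mu(dy)
=c\int|\widehat\mu(k)|^2\,|k|^{-d-\gamma}dk,\qquad c>0.$$
Thus $M(\mu)>0$ for $\mu\neq0$, and
$|\mu(\psi)|\leq C_\psi M(\mu)^{1/2}$ for $\psi\in C_c^\infty$. The
function
$$H=\prod_{i=1}^q(-u_{2i-1,2i})$$
belongs to $\cB$, and $H(\mu)=M(\mu)^q$. Since $\mu$ has mass zero,
(\ref{bessel}) shows that $M(\mu K_{0,t})$ is a martingale. Jensen's
inequality gives
\begin{equation}\label{jensen}
T_sH(\mu)\geq e^{-qs}H(\mu).
\end{equation}

\begin{lemma}\label{qc}
Let $e^{-\sigma}$ be the spectral radius of $T_1$ on $\cB/\cR$. Then
$\sigma\leq q$, and the essential spectral radius is at most
$e^{-q-1/2}$.
\end{lemma}
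\prf The first claim follows from (\ref{jensen}). By Theorem
\ref{th:flow} (i) and the local boundedness of $T_1(\omega^2)$, the
functions $T_1f$ with $\|f\|\leq1$ are locally equicontinuous. By
(\ref{lyap}) and Ascoli's theorem, for each $\eps>0$ they are covered
by finitely many balls of radius $e^{-q-1/2}+\eps$. The same is then
true in the quotient. Such a radius bounds the essential spectral
radius \cite{nu}. \qed

\begin{lemma}\label{comp}
There is $s_0>0$ such that, for every nonzero $\mu\in\cM$, the
sequence $\beta_j=\E[H(\mu_{js_0})]$ satisfies the following, with
constants independent of $j$.
\begin{description}
\item[(i)] $\E\|\mu_{js_0}\|_N^n\leq C\beta_j$.
\item[(ii)] Let $J$ be continuous on $\cM$ and positive on
$\cM\setminus\{0\}$, with $J(c\nu)=c^nJ(\nu)$ for $c\geq0$. Then
$\beta_j\leq C\,\E[J(\mu_{js_0})]$.
\end{description}
Moreover, for $f\in\cB$ and $s>0$, the map $\mu\mapsto f(\mu_s)$ is
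continuous from $\cM$ to $L^1$.
\end{lemma}
\prf Fix $s>0$ and write $\mu_s=\int\kappa(x)\mu(dx)$. Give random
measures the norm $(\E\|\cdot\|_N^n)^{1/n}$. By Theorem \ref{th:flow}
(ii), $\kappa$ is continuous for this norm. By Lemma \ref{two} (i),
the norm of $\kappa(x)$ is at most $C(1+e^{-Ns/\gamma}|x|^N)$, with $C$
independent of $s$. Let $(\psi_i)$ be a fine smooth partition of unity
on a large ball, and take $x_i$ in the support of $\psi_i$. Then
$\mu_s-\sum_i\mu(\psi_i)\kappa(x_i)$ has norm at most
$3Ce^{-Ns/\gamma}\|\mu\|_N$.

If this error is measured with $\|\cdot\|_{n+2}$ in place of
$\|\cdot\|_N$, it can be made an arbitrarily small multiple of
$\|\mu\|_N$. This proves the last assertion. Taking $s=s_0$ large, we
also obtain, for all $\mu\in\cM$,
$$\E\|\mu_{s_0}\|_N^n\leq\tfrac12e^{-qs_0}\|\mu\|_N^n+CH(\mu).$$
Set $\alpha_j=\E\|\mu_{js_0}\|_N^n$. The Markov property and
(\ref{jensen}) give
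$\alpha_{j+1}/\beta_{j+1}\leq\frac12\alpha_j/\beta_j+C$, which proves
(i).

The part of the unit ball where $H\geq\eps$ is compact and does not
contain $0$, so $J$ has a positive minimum there. By homogeneity,
$H\leq\eps\|\cdot\|_N^n+C_\eps J$ on $\cM$. For small $\eps$, this and
(i) give (ii). \qed

The next lemma plays the role of a strong maximum principle.

\begin{lemma}\label{max}
Let $f_t$, $0\leq t\leq t_0$, be invariant functions, jointly
continuous in $(t,x)$, with $|f_t|\leq C\omega$ and $t_0>0$. Assume
that for some nonzero $\mu\in\cM$ and every $t$, we have
$f_t(\mu K_{0,t})\geq0$ a.s. Then $f_0\geq0$ on all of $\cM$.
\end{lemma}
\prf Let $h(t,x)$, $0\leq t\leq1$, be a smooth, compactly supported,
divergence free vector field, and let $\Phi$ be its flow at time $1$.
We first show that
\begin{equation}\label{orbit}
f_0(\Phi_*\mu)\geq0.
\end{equation}
Take $m>0$, and let $X^0$ be a particle started at a point $z$ outside
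the support of $h$. By Girsanov's theorem, add to $W$ the drift
$\tau^{-1}h(t/\tau,\cdot-X^0_t+z)$ on $[0,\tau]$. The squared
Cameron--Martin norm of a divergence free field is a multiple of
$\int(m^2+|k|^2)^{(d+\xi)/2}|\widehat h|^2dk$. Hence the Girsanov
density $G$ satisfies $\E[G^2]\leq e^{C/\tau}$.

Under the new law, for each particle $X$, the process $Y=X-X^0+z$ has
drift $\tau^{-1}h(t/\tau,Y)$, and its bracket grows at rate at most
$C|Y-z|^\xi$. Gronwall's lemma gives
$\|Y_\tau-\Phi(Y_0)\|_{L^p}\leq C_p\sqrt\tau(1+|Y_0|)$. Since $G$
depends only on $W$ and $X^0$, and $f_\tau$ is translation invariant,
it follows that
$$\lim_{\tau\to0}\E[G\,f_\tau(\mu K^m_{0,\tau})]=f_0(\Phi_*\mu)
\qquad\mbox{uniformly in } m.$$
For fixed $\tau$, the variables $f_\tau(\mu K^m_{0,\tau})$ are bounded
in every $L^p$, and converge in law to $f_\tau(\mu K_{0,\tau})$ as
$m\to0$. Indeed, if $f_\tau$ is bounded, their moments converge by
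Theorem \ref{th:flow} (i); the general case follows by truncation and
Minkowski's inequality. Their negative parts therefore tend to $0$ in
$L^2$. This proves (\ref{orbit}), using the hypothesis only along a
sequence $\tau\to0$.

Suppose now that $\mu$ has a density $\rho$. We use a theorem of
Brenier and Gangbo \cite{bg}. On a cube $Q$ of dimension $d\geq2$,
every doubly stochastic measure is a weak limit of images of Lebesgue
measure under maps $({\rm id},\Phi)$, where $\Phi$ is as above and $h$
is supported in $Q$. Let $\psi$ and $g$ be compactly supported
functions, bounded by $1$ and of integral zero. Since $\rho$ is not
constant, we can choose $\psi$ with $\mu(\psi)\neq0$. On a large
centered cube $Q$, the kernel $|Q|^{-1}(1+\psi(x)g(y))$ is doubly
stochastic. So (\ref{orbit}), multiplied by $|Q|^n$, shows that $f_0$
is nonnegative at the measure with density
$$\mu(\psi)g+\mu(Q)1_Q+|Q|\,\rho1_{Q^c}.$$
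As $Q$ increases to $\RR^d$, the last two terms tend to $0$ for
$\|\cdot\|_{n+2}$, because $\mu(Q)=-\mu(Q^c)$ and $N=n+2+d$. Since $n$
is even, we get $f_0(g\,dx)\geq0$. By homogeneity and continuity,
$f_0\geq0$ on $\cM$.

In general, $\E[\mu K_{0,t}]\neq0$ for small $t>0$. With positive
probability, $\mu K_{0,t}$ is thus nonzero, has a density, and
satisfies the hypothesis for $f_{t+\tau}$ at all small rational
$\tau$. Hence $f_t\geq0$ on $\cM$, and we let $t\to0$. \qed

\begin{theorem}\label{th:zero}
Set $\zeta_n=\gamma\sigma$.
\begin{description}
\item[(i)] There is a zero mode $Z_n$ of degree $\zeta_n$ such that
$Z_n(\mu)>0$ for all nonzero $\mu\in\cM$. Every zero mode which is not
a multiple of $Z_n$ has a strictly larger degree.
\item[(ii)] There are $\delta>0$ and a continuous linear form $\phi$
on $\cB$, vanishing on $\cR$, such that $\phi(H)=1$ and
$$\|e^{\sigma s}T_sf-\phi(f)Z_n\|_{\cB/\cR}\leq Ce^{-\delta s}\|f\|.$$
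\end{description}
\end{theorem}
\prf Let $V$ be the spectral subspace of $T_1$, in the
complexification of $\cB/\cR$, associated with the circle of radius
$e^{-\sigma}$. By Lemma \ref{qc}, it is nonzero and finite
dimensional. The semigroup $T_s$ acts continuously on $V$, since
$T_sf(\mu)$ is continuous in $s$. Let ${\bf Z}=(Z^1,\dots,Z^k)$ be a
maximal independent family of eigenvectors of its generator, with
$T_sZ^i=e^{-\lambda_is}Z^i$ and ${\rm Re}\,\lambda_i=\sigma$. Then
${\bf Z}_s=(e^{\lambda_is}Z^i(\mu_s))_{i\leq k}$ is a martingale.
Using the Euclidean norm, set
$$J(\mu)=\E|{\bf Z}_{s_0}|-|{\bf Z}_0|
=e^{\sigma s_0}\E|{\bf Z}(\mu_{s_0})|-|{\bf Z}(\mu)|\geq0.$$
This function is homogeneous of degree $n$, and continuous by Lemma
\ref{comp}.

We claim that $J$ vanishes at some $\mu\neq0$. Otherwise, fix
$\mu\neq0$ and put $z_j=e^{\sigma js_0}\E|{\bf Z}(\mu_{js_0})|$. The
two parts of Lemma \ref{comp} give
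$$c\,z_j\leq e^{\sigma js_0}\beta_j\leq C(z_{j+1}-z_j).$$
Hence $z_1>0$, and both $z_j$ and
$e^{\sigma js_0}\beta_j=e^{\sigma js_0}T_{js_0}H(\mu)$ grow
exponentially. This contradicts the definition of $\sigma$.

Take then $\mu\neq0$ with $J(\mu)=0$. Equality holds in the triangle
inequality, so ${\bf Z}_{s_0}$ lies a.s.\ on a fixed half-line issued
from $0$. By the martingale property, so does ${\bf Z}_s$ for
$s\leq s_0$. For each real linear form $\Lambda$ which is nonnegative
on this half-line, apply Lemma \ref{max} to
$$f_t=\Lambda\big((e^{\lambda_is}D_{e^{-s/\gamma}}Z^i)_{i\leq k}\big),
\qquad e^s=1+t.$$
We find that ${\bf Z}$ maps all of $\cM$ into the half-line. Therefore
$k=1$, a multiple $Z_n$ of $Z^1$ is nonnegative on $\cM$, and
$\lambda_1=\sigma$.

If $Z_n(\mu)=0$ for some $\mu\neq0$, then $Z_n(\mu_s)=0$ a.s.\ for all
$s$. Lemma \ref{max} would give $-Z_n\geq0$, which is absurd. So Lemma
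\ref{comp} (ii) applies with $J=Z_n$. Together with Lemma \ref{comp}
(i), it gives, for $\mu\neq0$,
\begin{equation}\label{bounded}
0<c\,Z_n(\mu)\leq e^{\sigma js_0}\E\|\mu_{js_0}\|_N^n
\leq Ce^{\sigma js_0}\beta_j\leq C'.
\end{equation}
This excludes a vector $Z'$ with $T_sZ'=e^{-\sigma s}(Z'+sZ_n)$. Hence
$V$ has dimension one, which is the estimate in (ii). By
(\ref{bounded}), $\phi(H)>0$, and we normalize $Z_n$ so that
$\phi(H)=1$.

Since $H$ is homogeneous, $T_sH=e^{-qs}\P_{e^s-1}H$. Thus
$Z_n=\lim_{t\to\infty}t^{\sigma-q}\P_tH$ in $\cB/\cR$. This formula
and (\ref{scaling}) show that $Z_n$ is a zero mode of degree
$\gamma\sigma$. Any zero mode $Z$ of degree $\zeta$ satisfies
$T_sZ=e^{-s\zeta/\gamma}Z$, which completes the proof of (i). \qed

By (ii), $\phi T_s=e^{-\sigma s}\phi$, and $\phi(f)\geq0$ whenever
$f\geq0$ on $\cM$. Note that $\zeta_n$, $Z_n$ and $\phi$ were defined
without reference to the forcing.

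\section{Structure functions and their exponents.}

\begin{theorem}\label{th:law}
Let $d\geq2$, $0<\xi<2$, and let $n$ be even. For every forcing
covariance $\chi$, there is $A_n\in(0,\infty)$ such that, for all
nonzero $\mu\in\cM$,
$$\E\Big[\Big(\int\theta(rx)\,\mu(dx)\Big)^n\Big]\sim
A_n\,Z_n(\mu)\,r^{\zeta_n}\qquad\mbox{as } r\to0.$$
In particular (\ref{law}) holds, and $\zeta_n$ is the least degree of
a zero mode.
\end{theorem}
\prf Write $\zeta=\zeta_n$, and let $\mu^r$ be the image of $\mu$ under
$x\mapsto rx$, with $r\leq1$. Set $\ell=(t+r^\gamma)^{1/\gamma}$ and
$e^s=(\ell/r)^\gamma$. By (\ref{scaling}) and Theorem \ref{th:zero},
\begin{eqnarray}
\E[f(\mu^rK_{0,t})]&=&T_sD_\ell f(\mu)\nonumber\\
&=&(r/\ell)^\zeta\Big(\phi(D_\ell f)Z_n(\mu)
+O\big((r/\ell)^{\gamma\delta}\|D_\ell f\|\big)\Big).\label{exp}
\end{eqnarray}
Let $v_t=(\mu^rK_{0,t})^{\otimes2}(\chi)$, which is nonnegative. The
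moment to be estimated is
$$F_n(\mu^r)=(n-1)!!\;\E\Big[\Big(\int_0^\infty v_t\,dt\Big)^q\Big].$$

First apply (\ref{exp}) to $f=\prod_i(\chi(x_{2i-1,2i})-\chi(0))$, for
which $\|D_\ell f\|\leq C\ell^{\gamma q}$. Since $\zeta\leq\gamma q$,
we get $\E[v_t^q]\leq Cr^\zeta$ for $t\leq1$. Next apply it to $F_n$.
By the Markov property, for fixed $t>0$,
$$\lim_{r\to0}r^{-\zeta}(n-1)!!\;
\E\Big[\Big(\int_t^\infty v_\tau\,d\tau\Big)^q\Big]=A(t)Z_n(\mu),$$
where $A(t)=t^{-\sigma}\phi(D_{t^{1/\gamma}}F_n)$. By Minkowski's
inequality, for $t\leq1$, all limit points of
$(r^{-\zeta}F_n(\mu^r))^{1/q}$ lie between $(A(t)Z_n(\mu))^{1/q}$ and
$(A(t)Z_n(\mu))^{1/q}+Ct$. So $r^{-\zeta}F_n(\mu^r)$ converges to
$A_nZ_n(\mu)$, where $A_n=\sup_{t\leq1}A(t)<\infty$.

It remains to see that $A_n>0$. By Jensen's inequality,
$F_n(\nu)\geq F_2(\nu)^q$ for all $\nu\in\cM$. Therefore
$$t^{\sigma-q}A(t)\geq\phi\Big(\prod_{i=1}^q
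\frac{F_2(t^{1/\gamma}|x_{2i-1,2i}|)-F_2(0)}{t}\Big).$$
By (\ref{F2}), the right side tends to $\chi(0)^q\phi(H)>0$ as
$t\to0$. \qed

We now compute $\zeta_n$. The bracket of $u_{ij}$ and $u_{kl}$ has
density
\begin{equation}\label{Gamma}
\Gamma_{ij,kl}=\frac{\gamma^2}{|x_{ij}|^\xi|x_{kl}|^\xi}\;
x_{ij}\cdot[a]\,x_{kl},
\end{equation}
where $[g]=g(x_{il})+g(x_{jk})-g(x_{ik})-g(x_{jl})$. By
(\ref{bessel}),
$|\Gamma_{ij,kl}|\leq\frac{2\gamma}d\sqrt{u_{ij}u_{kl}}$; in particular
$\Gamma_{ij,kl}$ is continuous. Since $\cL_nu_{ij}=1$, we have
$\cL_nH=\binom q2H'$ modulo $\cR$, where
$$H'=\Gamma_{12,34}\prod_{i=3}^q(-u_{2i-1,2i}).$$
Differentiate $\phi(\P_tH)=(1+t)^{q-\sigma}\phi(H)$ at $t=0$. This
gives $\zeta_2=\gamma$ and, for $n\geq4$, the exact identity
\begin{equation}\label{exact}
\zeta_n=\frac{n\gamma}2-\frac{n(n-2)}8\,\gamma\,
\frac{\phi(H')}{\phi(H)}.
\end{equation}

From now on we regard $\phi$ as a signed measure, and normalize it to
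have total variation $1$. In each of the two limits, $T_s$ approaches
a nondegenerate Ornstein--Uhlenbeck semigroup $T^0_s$, as follows.

\begin{description}
\item[(a)] {\em $\xi\to0$ with $d$ fixed.} We view $\phi$ as an
invariant measure on the vector space $(\RR^d)^n/\RR^d$, and let $U$
be the complement of the diagonals. The generator
$\cL_n-\frac1\gamma x\cdot\nabla$ tends to
$\frac1{4d}\sum_i\Delta_i-\frac12x\cdot\nabla$. We set $l=n$.

\item[(b)] {\em $d\to\infty$ with $\xi$ fixed.} We view $\phi$ as a
measure in the variables $(w_{ij})\in U=\RR^{n(n-1)/2}$, invariant
under relabeling of the points. The state space contains any given
compact set when $d$ is large. Scalar products of the $x_{ij}$ are
linear in the squared distances. So (\ref{a}) and (\ref{Gamma}) show
that the diffusion matrix of $w$ is
\begin{equation}\label{Gamma0}
d\cdot\Gamma_{ij,kl}=\frac\gamma2\,
\frac{[\,|x|^2]\,[\,|x|^\xi]}{|x_{ij}|^\xi|x_{kl}|^\xi}
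+\frac{R_{ij,kl}(u)}{d-1},
\end{equation}
where $R$ does not depend on $d$ and is smooth near $u\equiv1$. At
$u\equiv1$ the first term is $2\gamma$, $\gamma/2$ or $0$, according as
the two pairs share two, one or no indices. This is the positive
definite matrix $\gamma I+\frac\gamma2B^{\rm T}B$, where $B$ is the
unsigned incidence matrix of the complete graph. The drift is $-w$. We
set $l=q$.
\end{description}
In both cases the coefficients converge in $C^\infty_{\rm loc}(U)$,
and the limit process does not leave $U$. Let $\pi$ be its invariant
Gaussian law.

\begin{lemma}\label{limit}
In both cases, the measures $|\phi|$ are tight on $U$ and have bounded
moments of order $l+1$. In case (a), they also integrate every power
of $|\log|x_{ij}||$, uniformly. Every weak limit $\phi_0$ of $\phi$ is
nonzero, and $\widehat{\phi_0}/\widehat\pi$ is a polynomial of degree
at most $l$.
\end{lemma}
\prf We have $|\phi|\leq e^\sigma|\phi|T_1$, so $0\leq\sigma\leq q$.
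By (\ref{lyap}), $|\phi|(\omega)\leq e^{-1/2}|\phi|(\omega)+C$. Since
$|\phi|(\omega)$ is finite, it is bounded. This gives the moments (in
case (a), $\gamma(q+1)\geq n+1$ for small $\xi$). Under $T_1$, the
variable $u_{ij}$ stochastically dominates a gamma variable of shape
$d/\gamma>1$ and mean $1-e^{-1}$. Hence
$|\phi|(u_{ij}\leq\eps)\leq C\eps$, which gives the logarithmic moments
and tightness on $U$.

Take a subsequence along which $\phi\to\phi_0$ and $\sigma\to\sigma_0$.
By interior parabolic estimates, the functions $T_1f$ with $|f|\leq1$
are equicontinuous on each compact subset of $U$, uniformly far enough
along the sequence. If $\phi_0$ were zero, tightness would give
$1=e^\sigma\sup_{|f|\leq1}\phi(T_1f)\to0$. So $\phi_0\neq0$.

For $f$ bounded and continuous, $T_sf\to T^0_sf$ locally uniformly on
$U$ \cite[Chapter 11]{sv}. Thus $\phi_0T^0_s=e^{-\sigma_0s}\phi_0$. The
drift of $T_s^0$ is $-q/l$ times the position. By Mehler's formula,
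$\Psi=\widehat{\phi_0}/\widehat\pi$ therefore satisfies
$\Psi(e^{-qs/l}k)=e^{-\sigma_0s}\Psi(k)$. It is homogeneous of degree
$l\sigma_0/q\leq l$ and of class $C^{l+1}$, so it is a polynomial of
degree at most $l$. \qed

\begin{theorem}\label{th:formula}
Let $n\geq4$ be even.
\begin{description}
\item[(a)] For fixed $d\geq2$, as $\xi\to0$,
$$\zeta_n=\frac n2(2-\xi)-\frac{n(n-2)}{2(d+2)}\,\xi+o(\xi).$$
\item[(b)] For fixed $\xi\in(0,2)$, as $d\to\infty$,
$$\zeta_n=\frac n2(2-\xi)-\frac{n(n-2)}{2d}\,\xi+o(1/d).$$
\end{description}
\end{theorem}
\prf It is enough to find the behavior of the ratio in (\ref{exact})
along a subsequence for which $\phi\to\phi_0$.

\medskip
{\bf (a)}: Let $H_0$ be the function $H$ for $\gamma=2$. For
$\mu\in\cM$, set $p=\int x\,d\mu$, so that $H_0(\mu)=(2|p|^2)^q$. Let
$f$ be an invariant polynomial of degree at most $n$. Only those
monomials of $f$ which are linear in each point contribute to
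$f(\mu)$. So $f(\mu)$ is a rotation invariant homogeneous polynomial
of degree $n$ in $p$. It follows that $f$ is a multiple of $H_0$
modulo $\cR$.

Let $g$ be the centered Gaussian density with covariance $I/(2d)$, and
let $\mu_*=\partial_1g\,dx$. Since $\phi$ vanishes on $\cR$, there is a
constant $c$ such that $\phi_0(f)=cf(\mu_*)$ for all the polynomials
$f$ above. Average $\mu_*^{\otimes n}$ over rotations and project it on
$(\RR^d)^n/\RR^d$. The Fourier transform of the resulting measure is
$\widehat\pi$ times a polynomial of degree $n$. Measures of this form
are determined by their moments of order at most $n$. By Lemma
\ref{limit}, $\phi_0$ is $c$ times this measure, and $c\neq0$.

By (\ref{a}) and (\ref{Gamma}), locally uniformly on $U$,
$$\frac{\Gamma_{12,34}}\xi\to\frac2d\;x_{12}\cdot[b]\,x_{34},\qquad
b(x)=\log|x|\;I-\frac{\hat x\otimes\hat x}{d-1}.$$
For $\xi\leq1/4$, we have
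$|H'|/\xi\leq C(1+|x|)^{n+1/4}(1+\sum|\log|x_{ij}||)$. By Lemma
\ref{limit}, we can therefore pass to the limit in $\phi(H')/\xi$, and
also in $\phi(H)$.

The measure $\mu_*$ has mass zero and $p=-e_1$. So each of the four
terms of $x_{12}\cdot[b]x_{34}$ has integral $\kappa$ with respect to
$\mu_*^{\otimes4}$, where
$$\kappa=-\iint b_{11}(x-y)\,\mu_*(dx)\mu_*(dy)
=\E[b_{11}(Y)(d^2Y_1^2-d)]$$
and $Y$ is centered Gaussian with covariance $I/d$. Isotropy and
Gaussian integration by parts give
$$\E[(d^2Y_1^2-d)\log|Y|]=\E[(d|Y|^2-d)\log|Y|]=1.$$
Since $\E[\hat Y_1^4]=3/(d(d+2))$, we also have
$$\E[\hat Y_1^2(d^2Y_1^2-d)]=\frac{3d}{d+2}-1=\frac{2(d-1)}{d+2}.$$
Hence $\kappa=d/(d+2)$, and
$$\frac{\phi(H')}{\xi\,\phi(H)}\longrightarrow
\frac{(2/d)\cdot4\kappa\cdot2^{q-2}}{2^q}=\frac2{d+2}.$$
We conclude with (\ref{exact}), since $\gamma\to2$.

\medskip
{\bf (b)}: A monomial of degree at most $q$ in the $w_{ij}$ omits one
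of the $n$ points, unless its factors form a perfect matching. So all
moments of $\phi_0$ of order at most $q$ vanish, except those of the
perfect matchings, which have a common value $c$. By Lemma
\ref{limit}, $c\neq0$. Modulo $\cR$,
$$(-1)^qd^{q/2}H=\prod_{i=1}^qw_{2i-1,2i},\qquad
(-1)^qd^{q/2+1}H'=d^2\,\Gamma_{12,34}\prod_{i=3}^qw_{2i-1,2i}.$$
Expanding (\ref{Gamma0}) at $u\equiv1$, we get, locally uniformly in
$w$,
$$d^2\,\Gamma_{12,34}\to\frac\xi\gamma\,
(w_{14}+w_{23}-w_{13}-w_{24})^2+R_{12,34}(1).$$
Moreover, $d^2|\Gamma_{12,34}|\leq C(1+|w|^2)$. When $|w|/\sqrt d$ is
small, this follows from the same expansion. Otherwise it follows from
$|\Gamma_{12,34}|\leq\frac{2\gamma}d\sqrt{u_{12}u_{34}}$. By Lemma
\ref{limit}, we can again pass to the limit. The only terms which
involve all four points are
$\frac\xi\gamma(2w_{14}w_{23}+2w_{13}w_{24})$. Therefore
$$d\,\frac{\phi(H')}{\phi(H)}\longrightarrow\frac{4\xi}\gamma,$$
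and (\ref{exact}) gives the result. \qed

\begin{remark}
Perturbation theory predicts that the remainders in Theorem
\ref{th:formula} are $O(\xi^2)$ and $O(d^{-2})$. The compactness
argument used here gives no rate.
\end{remark}

\end{document}
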